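\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ol}{\overline}
\newcommand{\seq}[1]{\langle #1\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Straight line programs of logarithmic length]{Reaching the elements of finite groups by \\ straight line programs of logarithmic length}
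\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every element of a finite group $G$ can be computed from any generating set by a straight line program of length $O(\log|G|)$. This replaces the bound $O(\log^2|G|)$ in the Reachability Lemma of Babai and Szemer\'edi by the optimal one. We also show that a nearly uniform random element of a black box group $G$ with $k$ generators can be produced with $O(k+\log|G|)$ group operations, pre-processing included. As a corollary, finite simple groups, almost simple groups and central extensions of simple groups are strongly $\log$-compressible, which answers questions of Nies and Tent. The main results rely on the Kazhdan constants of automorphism groups of free groups, and on a noncommutative version of Spielman's codes. They do not use the classification of finite simple groups.
\end{abstract}

\maketitle

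\section{Introduction}

Let $G$ be a nontrivial finite group with a generating set $S$. An element of $G$ can be specified by a word over $S$, but the shortest such word may have length about $|G|/2$. Far shorter specifications exist once we allow intermediate results to be used repeatedly.

\begin{definition}
A \emph{straight line program} (SLP) over $S$ starts from the elements of $S$, and in each step either multiplies two elements that are already available or inverts one. Its \emph{length} is the number of steps. For $A\subseteq G$ we write $\cost(A\mid S)$ for the least length of an SLP over $S$ after which all elements of $A$ are available.
\end{definition}

The Reachability Lemma of Babai and Szemer\'edi \cite{BS} from 1984 states that $\cost(g\mid S)\le(1+\log|G|)^2$ for each $g\in G$. (Logarithms are in base~$2$.) It is the starting point of the theory of black box groups. It is also a basic tool for obtaining short presentations \cite{BGKLP} and short first-order descriptions \cite{NT} of finite groups. Cyclic groups show that no bound below the order of $\log|G|$ is possible. Our first main result closes the gap.

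\begin{theorem}\label{t:reach}
There is a constant $C$ such that $\cost(g\mid S)\le C\log|G|$ for every nontrivial finite group $G$, every generating set $S$ and every $g\in G$.
\end{theorem}

For solvable groups such a bound is due to Thumm and Wei\ss~\cite{TW}. With a constant depending on $|S|$, it follows from the work of Lubotzky and Pak \cite{LP} on product replacement graphs, together with property~(T) for automorphism groups of free groups \cite{KNO,KKN}. However, a generating set without redundant elements can have as many as $\log|G|$ members. To our knowledge, the exponent $2$ had not been lowered for general groups and generating sets.

We obtain Theorem~\ref{t:reach} by showing that a suitable \emph{random} program reaches each element with about the same probability. A random element $x$ of $G$ is called \emph{$\varepsilon$-uniform} if $\bigl|\Pr[x=g]-1/|G|\bigr|\le\varepsilon/|G|$ for all $g\in G$. Here is our second main result.

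\begin{theorem}\label{t:random}
There is a randomized algorithm which, given generators $s_1,\dots,s_k$ of a finite group $G$, a bound $N\ge|G|$ and $0<\varepsilon<1$, returns an $\varepsilon$-uniform element of $G$ after
\[O(k+\log N+\log(1/\varepsilon))\]
multiplications and inversions. The implied constant is absolute.
\end{theorem}

The algorithm never compares group elements, so it applies to any black box group. The first polynomial time algorithm for this task was given by Babai \cite{Ba}; it takes $O(\log^5N)$ operations when $k=O(\log N)$. Cooperman \cite{Co} and Dixon \cite{Di} reduced this to $O(\log^2N+k\log N)$. In practice one uses the product replacement algorithm \cite{CLMNO}, which performs random Nielsen moves on a generating tuple. It was analysed in \cite{Pak,LP}, and its output can be strongly biased \cite{BP}. For a variant with an accumulator, Marcinkowski and Mizerka \cite{MM} obtained a nearly uniform output after $O(k^2\log N)$ steps.

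Applications of the Reachability Lemma often go through a \emph{pre-processing set}, that is, a set of $O(\log|G|)$ elements over which every element of $G$ is a word of length $O(\log|G|)$. The construction used in \cite{BS,BGKLP,NT} has cost $O(\log^2|G|)$. We can compute an entire such set for the price of a single element.

\begin{corollary}\label{c:cube}
With the input and the number of operations of Theorem~\ref{t:random}, one can compute $z_1,\dots,z_n\in G$, where $n=O(\log(N/\varepsilon))$, such that with probability at least $1-\varepsilon$ the following holds: for independent uniform bits $\alpha_i$, the product $z_1^{\alpha_1}\cdots z_n^{\alpha_n}$ is $\varepsilon$-uniform. In particular, for each generating set $S$ there is a pre-processing set $A$ with $\cost(A\mid S)=O(\log|G|)$.
\end{corollary}

Following Nies and Tent \cite{NT}, call a class of finite groups \emph{strongly $\log$-compressible} if for each $G$ in the class and each tuple $\ol g$ in $G$, some first-order formula of length $O(\log|G|)$ determines $(G,\ol g)$ up to isomorphism. The implied constant may depend on the length of the tuple. They proved this for finite simple groups and the empty tuple. In their final remark they asked about arbitrary tuples, about almost simple groups, and about central extensions of simple groups.

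\begin{corollary}\label{c:logic}
The following classes of finite groups are strongly $\log$-com\-press\-ible, by formulas with a bounded number of quantifier alternations: the simple groups, the almost simple groups, and the central extensions of simple groups.
\end{corollary}

Our algorithm first replaces the generators by a list $W$ of $O(k)$ words in them, which is computed by a fixed SLP of length $O(k)$. It then runs a random walk on $G^r$, where $r$ is an absolute constant. A step of the walk is a Nielsen move, or the multiplication of a coordinate by an entry of $W$. We prove that the spectral gap of this walk is bounded below independently of $G$ and $k$. Note that $G$ may need far more than $r$ generators.

Property~(T) reduces the problem to functions on $G^r$ that are invariant under Nielsen moves. The main point, established in Section~\ref{s:invariant}, is that on such functions the translations by elements $g\in G$ behave almost like the truth values of the statements ``$g\in U$'' for a subgroup $U$. So what we need is a list $W$ which has a fixed proportion of its entries outside each proper subgroup, and for which this can be verified by looking at boundedly many entries at a time. For $G=(\mathbb Z/2)^k$, a list of this kind with a program of length $O(k)$ is a good error-correcting code that can be encoded in linear time. Such codes were found by Spielman \cite{Sp}. In Section~\ref{s:good} we carry out a version of his recursion in an arbitrary finite group. The results above are derived in Sections~\ref{s:general} and~\ref{s:logic}. Remark~\ref{r:optimal} explains why the two theorems are optimal up to constant factors.

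\section{Background on Nielsen moves and expanders}\label{s:background}

Let $G$ be a finite group and $r\ge8$. A \emph{Nielsen move} is a permutation of $G^r$ which, for some fixed $i\neq j$, replaces the coordinate $x_i$ by one of $x_ix_j^{\pm1}$, $x_j^{\pm1}x_i$. There are $4r(r-1)$ such moves. We also view them as unitary operators on $\ell^2(G^r)$. Let
\[\I=\{f\in\ell^2(G^r)\colon \tau f=f\text{ for all Nielsen moves }\tau\},\]
and let $P$ be the orthogonal projection onto $\I$.

The Nielsen moves are induced on $G^r=\Hom(F_r,G)$ by the standard generators of $\SAut(F_r)$, the group of automorphisms of the free group $F_r$ that have determinant $1$ on the abelianization. In particular, the functions in $\I$ are invariant under even permutations of the coordinates. Kaluba, Kielak and Nowak proved that the Kazhdan constant of $\SAut(F_r)$ for these generators is at least a constant multiple of $\sqrt{(r-2)/(r^2-r)}$. We use their result in the following form.

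\begin{theorem}[\cite{KKN}]\label{t:KKN}
There is an absolute constant $\kappa>0$ such that for all $r\ge8$, all $G$ and all $f\in\ell^2(G^r)$,
\[\max_\tau\|\tau f-f\|\ \ge\ \frac{\kappa}{\sqrt r}\,\|f-Pf\|,\]
where $\tau$ ranges over the Nielsen moves.
\end{theorem}

The dependence on $r$ is important for us: property~(T) alone would not be enough.

By a \emph{$(D,\lambda)$-expander} we mean a $D$-regular graph, with loops and multiple edges allowed, whose normalized adjacency matrix $\Gamma$ satisfies $\|\Gamma-\Pi\|\le\lambda$. Here $\Pi$ is the projection onto the constant functions. We count edges with their direction, so that on $n$ vertices there are $Dn$ edges. For every $\lambda>0$ there are arbitrarily large powers $D$ of $2$ such that $(D,\lambda)$-expanders exist on every number of vertices. One obtains them as powers of a fixed family of expanders; see \cite{HLW}. We need two standard estimates in their vector-valued form.

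\begin{lemma}\label{l:expander}
Consider a $(D,\lambda)$-expander and a Hilbert space $\mathcal H$.
\begin{enumerate}
\item[(i)] If vectors $\xi_v,\eta_v\in\mathcal H$ are assigned to the vertices, then
\[\Bigl|\avg_{u\to v}\seq{\xi_u,\eta_v}-\seq{\avg_v\xi_v,\avg_v\eta_v}\Bigr|\le\lambda\Bigl(\avg_v\|\xi_v\|^2\,\avg_v\|\eta_v\|^2\Bigr)^{1/2}.\]
\item[(ii)] If unitary operators $Y_v$ on $\mathcal H$ are assigned to the vertices, then
\[\Bigl\|\avg_{v_1\to\dots\to v_\ell}Y_{v_1}\cdots Y_{v_\ell}-(\avg_vY_v)^\ell\Bigr\|\le\ell\lambda.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the space of $\mathcal H$-valued functions on the vertices, with the uniform probability measure. The left side of (i) is $|\seq{\xi,(\Gamma-\Pi)\eta}|$. For (ii), let $Y$ be the block diagonal operator with blocks $Y_v$, and let $\iota$ embed $\mathcal H$ as the constant functions. The average over walks is $\iota^*Y(\Gamma Y)^{\ell-1}\iota$. Now replace the factors $\Gamma$ by $\Pi$, one at a time.
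\end{proof}

The next lemma will provide a short local code.

\begin{lemma}\label{l:isolate}
For each $B\ge1$ there is $\delta>0$ with the following property. For every $D\ge1/\delta$ there is a family of at most $D/(2B)$ subsets of $\{1,\dots,D\}$ such that each nonempty subset of size at most $\delta D$ meets some member of the family in exactly one point.
\end{lemma}

\begin{proof}
Assume $\delta<1/4$, and let $s$ be a power of $2$ with $2\le s\le2\delta D$. Form a random set by including each point independently with probability $1/s$. If $s/2\le|X|\le s$, the random set meets $X$ in exactly one point with probability at least $\frac12(1-1/s)^{s-1}>1/6$. There are at most $(3D/s)^s$ such sets $X$. By the union bound, some choice of $\lceil6s\ln(3D/s)\rceil$ sets works for all of them. Summing over $s$, we have used $O(\delta\log(1/\delta))\cdot D$ sets. This is at most $D/(2B)$ if $\delta$ is small enough.
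\end{proof}

\section{Invariant functions and subgroups}\label{s:invariant}

In this section and the next, $o(1)$ denotes a quantity that tends to $0$ as $r\to\infty$, \emph{uniformly in the group, in the group elements and lists of elements involved, and in the function $f$}. It may depend on numerical parameters that have been fixed beforehand.

For $1\le i\le r$, define a unitary representation $R_i$ of $G$ on $\ell^2(G^r)$ by
\[(R_i(g)f)(x_1,\dots,x_r)=f(x_1,\dots,x_ig,\dots,x_r),\]
and extend it linearly to the group algebra $\CC G$. Operators belonging to different coordinates commute. Put
\[L_i(g)=1-\tfrac12\bigl(R_i(g)+R_i(g^{-1})\bigr)=\tfrac12(1-R_i(g))^*(1-R_i(g)).\]
Then $0\le L_i(g)\le2$.

We first note that an invariant function does not distinguish between translating one coordinate and translating two.

\begin{lemma}\label{l:diagonal}
Let $f\in\I$ and $g\in G$.
\begin{enumerate}
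\item[(i)] If $i\ne j$ and $Y$ lies in the algebra generated by the $R_l(G)$ with $l\neq i,j$, then $\seq{(1-R_i(g))R_j(g)Yf,f}=0$.
\item[(ii)] $\seq{L_1(g)L_2(g)f,f}\ge\frac14\seq{L_1(g)f,f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $\tau$ be the operator that substitutes $x_ix_j$ for $x_i$. Then $\tau R_i(g)R_j(g)=R_j(g)\tau$, because both sides substitute $(x_ix_jg,x_jg)$ for $(x_i,x_j)$. Since $\tau$ commutes with $Y$ and fixes $f$, we get $\seq{R_i(g)R_j(g)Yf,f}=\seq{R_j(g)Yf,f}$.

(ii). Write $a_i=1-R_i(g)$. By (i) we have $\seq{a_ia_jYf,f}=\seq{a_iYf,f}$. Applying this three times gives $\seq{a_1f,f}=\seq{a_1a_2a_3a_4f,f}$. Hence
\[\seq{L_1(g)f,f}=\re\seq{a_1f,f}\le\|a_3a_4f\|\,\|a_1^*a_2^*f\|=4\seq{L_1(g)L_2(g)f,f},\]
where the last step uses the invariance of $f$ under even permutations.
\end{proof}

Next, averaging an operator over all coordinates nearly preserves $\I$. For $X\in\CC G$ let $\ol R(X)=\frac1r\sum_iR_i(X)$.

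\begin{lemma}\label{l:average}
For $f\in\I$ and $X\in\CC G$ we have $P\ol R(X)f=PR_1(X)f$ and
\[\|\ol R(X)f-PR_1(X)f\|\le\frac4{\kappa\sqrt r}\,\|R_1(X)f\|.\]
\end{lemma}

\begin{proof}
By the invariance under even permutations, neither $PR_i(X)f$ nor $\|R_i(X)f\|$ depends on $i$. A Nielsen move $\tau$ involving the coordinates $i,j$ fixes $R_l(X)f$ for $l\ne i,j$. Therefore $\|(\tau-1)\ol R(X)f\|\le\frac4r\|R_1(X)f\|$. Now apply Theorem~\ref{t:KKN}.
\end{proof}

For $g\in G$ define an operator on $\I$ by
\[p(g)f=PR_1(g)f.\]
We have $\|p(g)\|\le1$, $p(1)=1$ and $p(g)^*=p(g^{-1})$. These operators approximately satisfy the equations that characterize the indicator function of a subgroup.

\begin{lemma}\label{l:relations}
For all $g,h\in G$,
\[\|p(g)p(h)-p(h)p(g)\|=o(1)\quad\text{and}\quad\|p(hg)p(g)-p(h)p(g)\|=o(1).\]
\end{lemma}

\begin{proof}
Let $f\in\I$ be a unit vector. By Lemma~\ref{l:average}, $p(g)p(h)f=P\ol R(g)P\ol R(h)f$ is within $o(1)$ of $P\ol R(g)\ol R(h)f$. The commutator of $\ol R(g)$ and $\ol R(h)$ has norm at most $2/r$. This proves the first estimate.

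For the second, let $u=\frac1{r-1}\sum_{i\ge2}R_i(g)f$. Then $\|p(g)f-u\|=o(1)$, again by Lemma~\ref{l:average}. Since
\[p(hg)p(g)f-p(h)p(g)f=PR_1(h)(R_1(g)-1)p(g)f,\]
it suffices to show that $\|(1-R_1(g))u\|=o(1)$. The square of this norm is
\[\frac1{(r-1)^2}\sum_{i,j\ge2}\bigl\langle\bigl[(1-R_1(g))+(1-R_1(g^{-1}))\bigr]R_i(g)R_j(g^{-1})f,f\bigr\rangle.\]
The terms with $i\ne j$ vanish. Indeed, Lemma~\ref{l:diagonal}(i) applies to the first summand in the square bracket with $Y=R_j(g^{-1})$. It applies to the second with $g^{-1}$ in place of $g$ and $Y=R_i(g)$. The terms with $i=j$ contribute at most $4/(r-1)$.
\end{proof}

We can now transfer inequalities from subgroups to the operators $p(g)$. The idea that averages over many coordinates become classical variables is familiar from St\o rmer's version of de Finetti's theorem \cite{St}.

\begin{proposition}\label{p:transfer}
Fix a real polynomial $\Phi$ in noncommuting variables $X_w$, where $w$ ranges over a free group $F_\ell$. Suppose that for every subgroup $U\le F_\ell$ the value of $\Phi$ is nonnegative when we put $X_w=1$ for $w\in U$, and $X_w=0$ otherwise. For $\ol y\in G^\ell$, let $\Phi(\ol y)$ be the operator obtained by substituting $p(w(\ol y))$ for $X_w$. Then
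\[\re\seq{\Phi(\ol y)f,f}\ge-o(1)\|f\|^2\qquad\text{for all }f\in\I.\]
\end{proposition}

\begin{proof}
Otherwise there are $\eta>0$, numbers $r_n\to\infty$, groups $G_n$ and tuples $\ol y_n$ such that the self-adjoint part of $\Phi(\ol y_n)$, acting on the corresponding space $\I_n$, has an eigenvalue below $-\eta$. Let $\mathcal A$ be the $C^*$-algebra of bounded sequences of operators on the spaces $\I_n$, modulo the sequences that tend to $0$ in norm. Let $p_w\in\mathcal A$ be the class of the sequence $(p(w(\ol y_n)))_n$. By Lemma~\ref{l:relations} the $p_w$ commute, and
\[p_1=1,\qquad p_w^*=p_{w^{-1}},\qquad p_{vw}p_w=p_vp_w.\]
So they generate a commutative unital $C^*$-algebra.

Let $\chi$ be a character of this algebra. Taking $v=1$ we see that $\chi(p_w)\in\{0,1\}$. The three equations now say that $U=\{w\colon\chi(p_w)=1\}$ contains $1$ and is closed under inverses and products. By hypothesis, $\chi$ is nonnegative on the class of $(\Phi(\ol y_n))_n$. As $\chi$ was arbitrary, this class is a positive element of $\mathcal A$. Hence the negative parts of the self-adjoint parts of the $\Phi(\ol y_n)$ tend to $0$ in norm, which is a contradiction.
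\end{proof}

\section{Good lists of generators}\label{s:good}

A \emph{list} is a finite nonempty sequence of elements of $G$, and $|A|$ denotes the length of the list $A$. Let $L_i(A)$ be the average of the operators $L_i(a)$ over the entries $a$ of $A$. Define an operator on $\I$ by
\[T(A)f=PL_1(A)f.\]
Then $0\le T(A)\le2$. For a subgroup $K\le G$ let
\[\I_K=\{f\in\I\colon R_1(g)f=f\text{ for all }g\in K\},\]
and let $P_K$ be the orthogonal projection onto $\I_K$. The kernel of $T(A)$ is $\I_{\seq A}$. By symmetry, the functions in $\I_K$ are fixed by $R_i(K)$ for every $i$. In particular $\I_G$ consists of the constants, while $\I_{\{1\}}=\I$. For $K\le H$ we write $\I_K\ominus\I_H$ for the orthogonal complement of $\I_H$ in $\I_K$.

\begin{definition}
Let $K\le H\le G$, and let $A$ be a list with entries in $H$. We say that $A$ has \emph{gap $\gamma$ for $H$ over $K$} if
\[\seq{T(A)f,f}\ge\gamma\|f\|^2\qquad\text{for all }f\in\I_K\ominus\I_H.\]
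We say that $A$ is \emph{good for $H$} if it has gap $1/3$ for $H$ over the trivial group.
\end{definition}

Thus a list with entries in $H$ is good for $H$ if and only if $T(A)\ge\frac13(1-P_H)$ on $\I$. A list of identity elements is good for the trivial group. This section is devoted to the following result.

\begin{proposition}\label{p:good}
There are absolute constants $r$ and $\beta$ as follows. For each power $m$ of $2$ there is an SLP of length $O(m)$, depending only on $m$, which turns any list $A$ of length $m$ in any finite group into a list $W(A)$ of length $\beta m$ that is good for $\seq A$.
\end{proposition}

We begin with a relative version of Lemma~\ref{l:average}.

\begin{lemma}\label{l:relative}
Suppose that some list is good for $K$. Then for $f\in\I_K$ and $X\in\CC G$,
\[\|\ol R(X)f-P_KR_1(X)f\|\le o(1)\|R_1(X)f\|.\]
In particular, $\|(1-P_K)T(A)P_K\|=o(1)$ for every list $A$.
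\end{lemma}

\begin{proof}
Let $u=\ol R(X)f$ and $v=Pu=PR_1(X)f$. For $g\in K$, the operator $R_1(g)$ fixes $R_i(X)f$ for all $i\ne1$. So $\|(1-R_1(g))u\|\le\frac2r\|R_1(X)f\|$. By Lemma~\ref{l:average} we conclude that $\|(1-R_1(g))v\|\le o(1)\|R_1(X)f\|$. If $W$ is good for $K$, then
\[\tfrac13\|v-P_Kv\|^2\le\seq{T(W)v,v}=\tfrac12\avg_{g\in W}\|(1-R_1(g))v\|^2\le o(1)\|R_1(X)f\|^2.\]
Since $P_Kv=P_KR_1(X)f$, this and Lemma~\ref{l:average} give the first statement. For the second, choose $X$ with $R_1(X)=L_1(A)$, so that $v=T(A)f$.
\end{proof}

\subsection{Increasing the gap via random subproducts}

Any fixed gap can be raised to $1/3$ at the cost of making the list longer by a constant factor. We combine the random subproducts of \cite{BCFLS} with sampling along an expander, in the manner of the distance amplification for codes in \cite{ABNNR}.

\begin{lemma}\label{l:amplify}
For each $0<\gamma<1$ there are a power $b(\gamma)$ of $2$ and an operation $A\mapsto A^\sharp$ on lists, with $|A^\sharp|=b(\gamma)|A|$, such that the following hold.
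\begin{enumerate}
\item[(i)] The entries of $A^\sharp$ are words in the entries of $A$. These words depend only on $\gamma$ and $|A|$, and their length is bounded in terms of $\gamma$.
\item[(ii)] Let $r$ be sufficiently large in terms of $\gamma$. If some list is good for $K$, and $A$ has gap $\gamma$ for $H$ over $K$, then $A^\sharp$ has gap $1/3$ for $H$ over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\ell$ with $(1-\gamma/2)^\ell\le1/10$. Let $A'$ be the list obtained by replacing each entry $a$ of $A$ by the four entries $a,a^{-1},1,1$. Let $A''$ consist of $A'$ and $|A'|$ further identity elements. The average of $R_1$ over $A''$ is $M=1-\frac14L_1(A)$. Take a $(D_0,1/(20\ell))$-expander on the positions of $A''$, where $D_0$ is a power of $2$ depending only on $\ell$. For each walk through $\ell$ vertices, multiply the entries at these positions in order. Let $A^\sharp$ be the list of all these products. Then (i) holds, and $b(\gamma)=8D_0^{\ell-1}$.

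Let $f\in\I_K\ominus\I_H$ be a unit vector. By Lemma~\ref{l:expander}(ii),
\begin{equation}\label{e:walk}
\seq{T(A^\sharp)f,f}\ge1-\seq{M^\ell f,f}-\tfrac1{20}.
\end{equation}

Let $y_1,\dots,y_\ell$ be the free generators of $F_\ell$, and consider
\[\Phi=\tfrac12+\tfrac12X_{y_1}\cdots X_{y_\ell}-2^{-\ell}\sum_{\alpha\in\{0,1\}^\ell}X_{y_1^{\alpha_1}\cdots y_\ell^{\alpha_\ell}}.\]
This polynomial satisfies the hypothesis of Proposition~\ref{p:transfer}. For $U=F_\ell$ its value is $0$. Otherwise let $j$ be least with $y_j\notin U$. Two products whose exponents differ only at position $j$ cannot both lie in $U$, so at most half of the products do.

We apply the proposition to independent random entries $y_1,\dots,y_\ell$ of $A'$ and take expectations. The expectation of $p(y_j)$ is $V=1-\frac12T(A)$, and $y_j^{\alpha_j}$ is distributed like a random entry of $A''$. Therefore
\begin{equation}\label{e:subproduct}
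\seq{M^\ell f,f}\le\tfrac12+\tfrac12\seq{V^\ell f,f}+o(1).
\end{equation}

Let $Q=P_K-P_H$. We have $0\le V\le1$, and $\|QVQ\|\le1-\gamma/2$ by hypothesis. As $V$ is self-adjoint and fixes $\I_H$ pointwise, $P_HVQ=0$. Together with Lemma~\ref{l:relative} this gives $\|(1-Q)VQ\|=o(1)$. Hence
\[\|V^\ell f\|\le(1-\gamma/2)^\ell+o(1)\le\tfrac1{10}+o(1).\]
Now \eqref{e:walk} and \eqref{e:subproduct} yield $\seq{T(A^\sharp)f,f}\ge\frac25-o(1)$, which is at least $\frac13$ for large~$r$.
\end{proof}

\subsection{Obtaining a relative gap via check words}

We next show that every list has a fixed gap over a subgroup with far fewer generators. These generators correspond to the parity checks of an expander code \cite{Ta,SS}. As in Ozawa's criterion for property~(T) \cite{Oz}, the gap comes from bounding the square of an operator below by a multiple of the operator.

\begin{lemma}\label{l:checks}
For each power $B$ of $2$ there are $0<\gamma<1$ and a power $D\ge2B$ of $2$ such that, for all $r$ sufficiently large in terms of $B$, the following hold. Let $A$ be a list whose length $m$ is a power of $2$, and let $H=\seq A$.
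\begin{enumerate}
\item[(i)] If $m<D$, then $A$ has gap $\gamma$ for $H$ over $K=\{1\}$.
\item[(ii)] If $m\ge D$, there is a list $A^\flat$ of $m/B$ words of length at most $D$ in the entries of $A$, the words depending only on $B$ and $m$, with this property: if some list is good for $K=\seq{A^\flat}$, then $A$ has gap $\gamma$ for $H$ over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta<1$ from Lemma~\ref{l:isolate} and put $\lambda=\delta^2/32$. Choose a power $D\ge\max(2B,1/\delta)$ of $2$ for which $(D,\lambda)$-expanders of all sizes exist. Let
\[\gamma=\min\bigl(\delta^2/16,\,1/(8D)\bigr).\]
Let $\mathcal F$ be the family given by Lemma~\ref{l:isolate}, padded with copies of the empty set so that it has exactly $D/(2B)$ members.

Suppose that $m\ge D$. Label the $m$ edges of a $(D,\lambda)$-expander on $m/D$ vertices by the entries of $A$. For a vertex $v$, let $A_v^+$ and $A_v^-$ be the lists of labels on the edges leaving $v$ and entering $v$, respectively. We call these lists of length $D$ the \emph{local lists}. For each local list $(y_1,\dots,y_D)$ and each $J\in\mathcal F$, form the \emph{check word} $y_J=\prod_{j\in J}y_j$, with the factors in increasing order. The list $A^\flat$ of all check words has length $2\cdot\frac mD\cdot\frac D{2B}=m/B$.

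Fix $f\in\I_K$. For lists $Y,Z$, which may consist of single elements, write
\[e(Y)=\seq{L_1(Y)f,f},\qquad e(Y,Z)=\seq{L_1(Y)L_2(Z)f,f}.\]
These numbers are nonnegative. They do not change if we use any other two distinct coordinates; in particular $e(Y,Z)=e(Z,Y)$. We will show that
\begin{equation}\label{e:quadratic}
e(A,A)\ge(2\gamma-o(1))\,e(A).
\end{equation}
In case (i) this is immediate from Lemma~\ref{l:diagonal}(ii), since
\[e(A,A)\ge m^{-2}\sum_{a\in A}e(a,a)\ge e(A)/(4m).\]
Steps 1 and 2 below prove it in case (ii). Step 3 deduces the gap in both cases.

\medskip\noindent
1. An inequality for a local list $Y=(y_1,\dots,y_D)$:

Regard the $y_j$ for a moment as free generators of $F_D$. If a subgroup $U$ contains all the check words $y_J$ but omits some $y_i$, then it omits more than $\delta D$ of the $y_j$. For otherwise some check word would have exactly one factor outside $U$. So for each $i$, Proposition~\ref{p:transfer} applies to
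\[\Phi=\frac1D\sum_j(1-X_{y_j})+\sum_{J\in\mathcal F}(1-X_{y_J})-\delta(1-X_{y_i}).\]
We use it with $r-1$ coordinates. Let $h$ be a function on $G^{r-1}$ that is invariant under the Nielsen moves and under $R_1(K)$. The check words lie in $K$, so their terms vanish on $h$, and we obtain
\[\seq{L_1(Y)h,h}\ge\delta\seq{L_1(y_i)h,h}-o(1)\|h\|^2.\]
For any $g\in G$ and any fixed value of $x_r$, the function $(1-R_r(g))f$ of the remaining coordinates is such an $h$. Summing over $x_r$ gives
\begin{equation}\label{e:local}
e(Y,g)\ge\delta\,e(y_i,g)-o(1)\,e(g)\qquad\text{for all }g\in G.
\end{equation}
Note that the error is now proportional to $e(g)$, rather than to $\|f\|^2$.

\medskip\noindent
2. Averaging over the edges:

Let $a$ be the label of an edge $u\to v$. First apply \eqref{e:local} with $Y=A_u^+$ and average over $g\in A_v^-$. Then apply it with $Y=A_v^-$ and $g=a$, and use Lemma~\ref{l:diagonal}(ii). This yields
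\begin{align*}
e(A_u^+,A_v^-)&\ge\delta\,e(a,A_v^-)-o(1)\,e(A_v^-)\\
&\ge(\delta^2/4-o(1))\,e(a)-o(1)\,e(A_v^-).
\end{align*}
So the average of $e(A_u^+,A_v^-)$ over all edges is at least $(\delta^2/4-o(1))\,e(A)$.

On the other hand, apply Lemma~\ref{l:expander}(i) to $\xi_u=L_1(A_u^+)f$ and $\eta_v=L_2(A_v^-)f$. We have $\|\xi_u\|^2\le2e(A_u^+)$ and $\|\eta_v\|^2\le2e(A_v^-)$. Thus the same average is at most $e(A,A)+2\lambda\,e(A)$. Since $\delta^2/4-2\lambda\ge2\gamma$, we obtain~\eqref{e:quadratic}.

\medskip\noindent
3. From \eqref{e:quadratic} to the gap:

The self-adjoint operator $P_KT(A)P_K$ preserves $\I_K\ominus\I_H$. Let $f$ be a unit eigenvector in this space, with eigenvalue $\theta=e(A)$. Then $\theta>0$, because $\ker T(A)=\I_H$. Let $u=\frac1r\sum_iL_i(A)f$. By \eqref{e:quadratic},
\[\|u\|^2\ge(1-1/r)\,e(A,A)\ge(2\gamma-o(1))\,\theta.\]
We have $P_Ku=P_KL_1(A)f=\theta f$. By Lemma~\ref{l:relative},
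\[\|u\|^2=\theta^2+\|u-P_Ku\|^2\le\theta^2+o(1)\|L_1(A)f\|^2\le\theta^2+o(1)\,\theta.\]
Hence $\theta\ge2\gamma-o(1)\ge\gamma$ for large $r$.
\end{proof}

\subsection{The recursion}

The last step of each round below restores the gap to the fixed value $1/3$. For this reason the errors do not accumulate, and a single value of $r$ serves for all $m$.

\begin{proof}[Proof of Proposition~\ref{p:good}]
We choose the constants in the following order. With the notation of Lemma~\ref{l:amplify}, let $B=2b(1/7)$. Let $\gamma$ and $D$ be given by Lemma~\ref{l:checks} for this $B$. Let $\beta=B\,b(\gamma)$. Finally, take $r$ large enough for Lemma~\ref{l:checks}, for Lemma~\ref{l:amplify} with the two parameters $\gamma$ and $1/7$, and for inequality \eqref{e:union} below.

We define $W(A)$ by recursion on $m=|A|$. Let $H=\seq A$. If $m<D$, let $K=\{1\}$ and let $W'$ be a list of $b(\gamma)m$ identity elements. If $m\ge D$, let $K=\seq{A^\flat}$ and $W'=W(A^\flat)$. In either case, using the inductive hypothesis in the second, $W'$ is good for $K$ and has length $\beta m/B=b(\gamma)m$.

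By Lemma~\ref{l:checks}, $A$ has gap $\gamma$ for $H$ over $K$. So Lemma~\ref{l:amplify} provides a list $A^\sharp$ of length $b(\gamma)m$ with gap $1/3$ for $H$ over $K$. Let $Z$ be the concatenation of $A^\sharp$ and $W'$. These two lists have the same length, so $T(Z)=\frac12(T(A^\sharp)+T(W'))$.

Write a given $f\in\I\ominus\I_H$ as $f_1+f_2$, where $f_1\in\I_K\ominus\I_H$ and $f_2\in\I\ominus\I_K$. Then $\seq{T(W')f,f}\ge\frac13\|f_2\|^2$. By the positivity of $T(A^\sharp)$ and Lemma~\ref{l:relative},
\[\seq{T(A^\sharp)f,f}\ge\seq{T(A^\sharp)f_1,f_1}-2|\seq{T(A^\sharp)f_1,f_2}|\ge\tfrac13\|f_1\|^2-o(1)\|f\|^2.\]
Therefore
\begin{equation}\label{e:union}
\seq{T(Z)f,f}\ge(\tfrac16-o(1))\|f\|^2\ge\tfrac17\|f\|^2.
\end{equation}
So $Z$ has gap $1/7$ for $H$ over the trivial group. Let $W(A)$ be the result of applying Lemma~\ref{l:amplify} to $Z$ with parameter $1/7$. It is good for $H$, and its length is $b(1/7)\cdot2b(\gamma)m=\beta m$.

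Apart from the recursive call, we have formed $O(m)$ words of bounded length in elements computed earlier. The recursive call concerns a list of length at most $m/2$. So the whole program has length $O(m)$.
\end{proof}

\section{Reaching the elements of general finite groups}\label{s:general}

From now on $r$ is the constant of Proposition~\ref{p:good}. Suppose that $G=\seq{s_1,\dots,s_k}$. By repeating entries, we obtain a list $A$ of these generators whose length is a power of $2$ less than $2k$. Let $W=W(A)$. Consider the random walk on $G^r$ whose steps are as follows.
\begin{itemize}
\item With probability $1/2$, do nothing.
\item With probability $1/4$, apply a uniformly chosen Nielsen move.
\item With probability $1/4$, replace $x_1$ by $x_1w^{\pm1}$, for a uniformly chosen sign and entry $w$ of $W$.
\end{itemize}
Each step takes at most two group operations. Let $M$ be the transition matrix, and let $\Pi=P_G$ be the projection onto the constants.

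\begin{proposition}\label{p:gap}
There is an absolute constant $c>0$ such that $\|M-\Pi\|\le1-c$.
\end{proposition}

\begin{proof}
The matrix $M$ is symmetric and positive semidefinite, and
\[4\seq{(1-M)f,f}=\tfrac12\avg_\tau\|\tau f-f\|^2+\seq{L_1(W)f,f}.\]
Let $f$ be a unit vector orthogonal to the constants, and put $f'=f-Pf$. By Theorem~\ref{t:KKN}, the first term on the right is at least $\kappa^2\|f'\|^2/(8r^3)$. Since $W$ is good for $G$ and $0\le L_1(W)\le2$, the second term is at least
\[\tfrac12\seq{L_1(W)Pf,Pf}-\seq{L_1(W)f',f'}\ge\tfrac16\|Pf\|^2-2\|f'\|^2=\tfrac16-\tfrac{13}6\|f'\|^2.\]
Both terms are nonnegative. If $\|f'\|^2\le1/26$, the second is at least $1/12$. Otherwise the first is at least $\kappa^2/(208r^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:random}]
Compute $W$ with $O(k)$ operations. Run the walk from $(1,\dots,1)$ for $t$ steps, where $t$ is least such that $(1-c)^t\le\varepsilon N^{-r}$. Return the first coordinate. We have $t=O(\log N+\log(1/\varepsilon))$. By Proposition~\ref{p:gap}, each entry of $M^t$ differs from $|G|^{-r}$ by at most $(1-c)^t\le\varepsilon|G|^{-r}$. Summing over the other coordinates, we see that the output is $\varepsilon$-uniform.
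\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reach}]
A minimal generating subset of $S$ has at most $\log|G|$ elements. Apply Theorem~\ref{t:random} to this subset, with $N=|G|$ and $\varepsilon=1/2$. Each run of the algorithm is an SLP over $S$ of length $O(\log|G|)$, and $g$ is the output with positive probability.
\end{proof}

For the pre-processing set we take many samples from a single run of the walk.

\begin{proof}[Proof of Corollary~\ref{c:cube}]
Choose a constant $t_0$ with $\|M^{t_0}-\Pi\|\le1/10$. Start the walk at $(1,\dots,1)$, and let $z_j$ be its first coordinate at time $jt_0$. Given $z_1,\dots,z_n$, let $\mu$ be the distribution of $z_1^{\alpha_1}\cdots z_n^{\alpha_n}$, and put $\sigma=\sum_g(\mu(g)-1/|G|)^2$.

Let $\rho$ be the regular representation of $G$ on the functions with sum $0$. Let $\mathcal E$ be the space of operators on these functions, with the Hilbert--Schmidt norm. For $z\in G$ define a contraction $\Psi_z$ of $\mathcal E$ by
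\[\Psi_z(X)=\tfrac14(1+\rho(z))X(1+\rho(z))^*.\]
Then $|G|\sigma$ is the trace of $\rho(\mu)\rho(\mu)^*=\Psi_{z_1}\cdots\Psi_{z_n}(1)$. Since $\avg_z\rho(z)=0$, the average of the maps $\Psi_z$ sends $X$ to $\frac14(X+\avg_z\rho(z)X\rho(z)^*)$. So this average has norm at most $1/2$.

On $\mathcal E$-valued functions $F$ on $G^r$, define $(\Psi F)(x)=\Psi_{x_1}(F(x))$. We have just seen that $\|\Pi\Psi\Pi\|\le1/2$. Hence $\|M^{t_0}\Psi M^{t_0}\|\le3/4$, and so $\|(M^{t_0}\Psi)^n\|\le(3/4)^{\lfloor n/2\rfloor}$. Let $F$ be the constant function whose value is the identity operator; its norm is at most $|G|^{(r+1)/2}$. The expectation of $\Psi_{z_1}\cdots\Psi_{z_n}(1)$ is the value of $(M^{t_0}\Psi)^nF$ at $(1,\dots,1)$. The trace of an element of $\mathcal E$ is at most $|G|^{1/2}$ times its norm. Therefore the expectation of $\sigma$ is at most
\[|G|^{r/2}(3/4)^{\lfloor n/2\rfloor}.\]
For a suitable $n=O(\log(N/\varepsilon))$ this is at most $\varepsilon^3/|G|^2$. By Markov's inequality, $\sigma\le(\varepsilon/|G|)^2$ with probability at least $1-\varepsilon$, and then $\mu$ is $\varepsilon$-uniform.

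For the last statement, use a minimal generating subset of $S$, with $N=|G|$ and $\varepsilon=1/2$. Let $A=\{z_1,\dots,z_n\}$ for a successful run.
\end{proof}

\begin{remark}\label{r:optimal}
Over a single generator $s$, an SLP of length $t$ only produces powers $s^j$ with $|j|\le2^t$. So for cyclic groups the term $\log|G|$ is necessary in both theorems. The term $k$ in Theorem~\ref{t:random} is necessary as well: all generators but one may be trivial, so an algorithm has to access a fixed proportion of them.

Moreover, no group admits much shorter programs. There are at most $(2(k+t)^2)^t$ programs of length $t$ over $k$ generators. Hence for \emph{every} $G$ and every minimal generating set, some element has cost $\Omega(\log|G|/\log\log|G|)$.
\end{remark}

\section{Describing groups that are close to simple}\label{s:logic}

We use the language of groups and count each variable as one symbol, as in \cite{NT}. An SLP of length $t$ translates into an existential formula of length $O(t+1)$, with one variable for each step, which says that $y$ is the value of the program on $\ol x$. So by Theorem~\ref{t:reach}, once generators of a group $G$ have been named, any element of $G$ can be \emph{specified} by an existential formula of length $O(\log|G|)$.

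We also obtain a short formula expressing generation. The bound in \cite[Section~3]{NT} is $O(k\log v+\log^2v)$.

\begin{lemma}\label{l:generation}
For $k\ge1$ and $v\ge2$ there is an existential formula $\psi_{k,v}(y;x_1,\dots,x_k)$ without negation, of length $O(k\log v)$, with the following properties. In every group it implies that $y\in\seq{x_1,\dots,x_k}$. The converse holds whenever this subgroup has order at most $v$.
\end{lemma}

\begin{proof}
The formula first computes the list $W$ of Section~\ref{s:general} from $x_1,\dots,x_k$. It then asserts that there is a sequence of $r$-tuples which starts with $(1,\dots,1)$, proceeds by $t$ steps of the walk, and ends in a tuple with first coordinate $y$. Here $t=O(\log v)$ is as in the proof of Theorem~\ref{t:random} for $N=v$ and $\varepsilon=1/2$. Each step is expressed by a disjunction of length $O(k)$.
\end{proof}

From now on we use the classification of finite simple groups. Let $S$ be a nonabelian finite simple group. If $S$ is not a Ree group ${}^2G_2(q)$, it has a presentation with a bounded number of generators and relators and of total length $O(\log|S|)$ \cite[Theorem~A]{GKKL}. The simple Ree groups ${}^2G_2(q)$ are strongly $\log$-compressible with a bounded number of quantifier alternations \cite[Section~5.2]{NT}, and they have trivial Schur multiplier. The group $\Out(S)$ is solvable of derived length at most~$3$. Every group between $S$ and $\Aut(S)$ is generated by three elements \cite{DL}. Finally, every element of $S$ is a commutator \cite{LOST}.

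\begin{proof}[Proof of Corollary~\ref{c:logic}]
It suffices to describe $(G,\ol x)$ for one generating tuple $\ol x$. Indeed, we can then specify the entries of any given tuple $\ol g$, and quantify $\ol x$ existentially. Each formula below is understood to include the group axioms.

\medskip\noindent
1. Simple groups:

The Ree groups are already dealt with. For the other nonabelian groups we follow \cite[Section~5.1]{NT}. We say that $\ol x$ satisfies the relations of the short presentation, that some $x_i$ is nontrivial, and that $\forall y\,\psi_{k,|G|}(y;\ol x)$. A model is a nontrivial quotient of $(G,\ol x)$, and hence isomorphic to it. As $k$ is bounded, the length is $O(\log|G|)$. The same works for a group of prime order $q$, where the relation $x^q=1$ is expressed by repeated squaring.

\medskip\noindent
2. Almost simple groups $S\le G\le\Aut(S)$:

Let $\nu(y)$ say that $y$ is a value of the word $[[[u_1,u_2],[u_3,u_4]],[[u_5,u_6],[u_7,u_8]]]$. This existential formula of fixed length defines $S$ in $G$. Choose generators $a_1,a_2,a_3$ of $S$ and $x_1,x_2,x_3$ of $G$. We say that $\nu$ defines a normal subgroup which contains $\ol a$ and has trivial centralizer. We add the description of $(S,\ol a)$ from Step~1, with its quantifiers restricted to $\nu$. We specify the nine elements $x_i^{-1}a_jx_i$ over $\ol a$, and we say that $\forall y\,\psi_{3,|G|}(y;\ol x)$.

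Any model embeds into $\Aut(S)$ by conjugation, in such a way that each $x_i$ is mapped to the prescribed automorphism. As the model is generated by $\ol x$, it is isomorphic to $(G,\ol x)$.

\medskip\noindent
3. Central extensions of simple groups:

Write $Z(G)=\seq{z_1}\times\dots\times\seq{z_n}$, where $z_i$ has prime power order $q_i>1$. We say that each $z_i$ is central and has order $q_i$. We also say that every central element is in exactly one way a product $u_1\cdots u_n$ with $\psi_{1,q_i}(u_i;z_i)$ for all $i$. This has length $O(1+\sum_i\log q_i)$, and it determines the centre together with $\ol z$. If $G$ is abelian, we add the commutative law and are done.

Otherwise $S=G/Z(G)$ is nonabelian simple. Choose a tuple $\ol x$ of bounded length in $G$ whose image generates $S$. We describe $S$ together with this image by the formula of Step~1, with equality replaced by congruence modulo the centre.

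If $S$ is not a Ree group, we let $\ol x$ lift the generators of the short presentation, and we specify over $\ol z$ the values of its boundedly many relators on $\ol x$. These equations, together with the centrality and the orders of the $z_i$, form a presentation of $G$. A model is generated by $\ol x$ and $\ol z$, satisfies this presentation and has order $|G|$. So it is isomorphic to $(G,\ol x,\ol z)$.

If $S$ is a Ree group, then every model is the direct product of its centre and its derived subgroup, which is isomorphic to $S$. We choose $\ol x$ in the derived subgroup and require that each $x_i$ is a commutator. This again determines $(G,\ol x,\ol z)$.

\medskip
In each case the formula is a conjunction of parts with a bounded number of quantifier alternations. So its prenex form has a bounded number of alternations as well.
\end{proof}

\begin{remark}
Several questions remain.

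\noindent
1. We have not estimated the constants, and those given by the proof will be very large. It would be useful to know whether a small value of $r$ and a simpler list $W$ already suffice in Proposition~\ref{p:gap}.

\noindent
2. The published proof of Theorem~\ref{t:KKN} uses a certified computer calculation. Is there a proof of Theorem~\ref{t:reach} that avoids property~(T)?

\noindent
3. With unbounded quantifier alternation, generation can be expressed in length $O(k+\log v)$ \cite[Section~2]{NT}. We do not know whether this bound can be achieved in Lemma~\ref{l:generation}.
\end{remark}

\end{document}
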